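\documentclass[12pt,oneside]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}

\title{Embeddings of metric transformed Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $1\le p,q<\infty$, we determine the continuous metric preserving functions $F$ for which $L_q$, with the distance $F(\|x-y\|)$, embeds bi-Lipschitzly into $L_p$. If $1<p=q<2$, this happens exactly when $(2^{-u}F(2^u))^p$ is comparable to a convex function of $u$. In particular the truncation of $L_p$ does not embed into $L_p$ for $1<p<2$, which answers a question of Mendel and Naor. As an application, we show that the $L_p$-distortion of the truncation of $\ell_p^n$ has the exact order $(\log n/\log\log n)^{1/p}$.
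\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A function $F\colon[0,\infty)\to[0,\infty)$ is \emph{metric preserving} if $F\circ d$ is a metric whenever $d$ is. The basic examples are the powers $s^\theta$, $0<\theta\le1$, and the truncation
\[
T(s):=\min\{s,1\}.
\]
In embedding theory such functions are used to isolate one scale of a space. It is then important to know whether a subset of $L_p$ stays inside $L_p$, up to bounded distortion, after its metric is transformed.

For $p=2$ the answer is affirmative, by the work of Schoenberg \cite{S}. Mendel and Naor \cite[Section 5]{MN04} used stable random variables to treat $1\le p<2$. Their map has bounded image in $L_p$ and changes a small distance $s$ into about $s(\log(1/s))^{1/p}$. They asked whether the logarithm can be removed, that is, whether the truncation of $L_p$ embeds bi-Lipschitzly into $L_p$. They later proved that it does for $p=1$ \cite{MN15}. For $p>2$ it does not, because the unit ball of $L_p$ embeds uniformly into Hilbert space while $L_p$ does not \cite{AMM}. To our knowledge the range $1<p<2$ has remained open. The difficulty is that the truncation of $L_p$ embeds into $L_{p'}$ for every $p'<p$, and that differentiation gives no obstruction, $T$ being the identity near $0$. We answer the question, and we solve the same problem for every continuous transform and every pair of exponents.

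Kazukawa \cite{K} studied metric transforms of metric measure spaces of growing dimension. He took the function as the unknown and found necessary and sufficient conditions on it for convergence to be preserved. He then passed between the chordal and geodesic distances of spheres by the transform $2r\sin(s/2r)$. We study a similar question for embeddings. We test an embedding on transformed products of $n$ circles with the chordal distance. The same sine transform relates these spaces to flat tori, on which we can average and differentiate, and letting $n$ grow imposes a condition on $F$. In the opposite direction, we obtain embeddings by writing $F$ as a pointwise limit of combinations of elementary transforms.

\begin{dfn}
Let $F$ be a continuous metric preserving function and $(X,d)$ a metric space. We put $F(X):=(X,F\circ d)$. We denote by $c_p(X)$ the infimum of those $D$ for which some map $f\colon X\to L_p:=L_p([0,1])$ satisfies
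\[
d(x,y)\le\|f(x)-f(y)\|_p\le D\,d(x,y),\qquad x,y\in X,
\]
and we say that $X$ \emph{embeds into $L_p$} if $c_p(X)<\infty$. Two positive functions are \emph{comparable} if their ratio lies between two positive constants.
\end{dfn}

We now state the main results. In all of them, $F$ is a continuous metric preserving function.

\begin{thm}\label{crit}
Let $1<p<2$. The following {\rm(1)--(3)} are equivalent.
\begin{enumerate}
\item $F(L_p)$ embeds into $L_p$.
\item $F(\ell_p)$ embeds into $L_p$.
\item The function
\[
g_F(u):=\bigl(2^{-u}F(2^u)\bigr)^p,\qquad u\in\R,
\]
is comparable to a convex function.
\end{enumerate}
\end{thm}

\begin{thm}\label{large}
Let $2<q<\infty$ and $1\le p<\infty$. The following {\rm(1)--(3)} are equivalent.
\begin{enumerate}
\item $F(L_q)$ embeds into $L_p$.
\item $F(\ell_q)$ embeds into $L_p$.
\item $p\ge q$, and $F(s)$ is comparable to $s^{q/p}$ on $(0,\infty)$.
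\end{enumerate}
\end{thm}

For the truncation, $g_T(u)=\min\{1,2^{-pu}\}$ is not comparable to any convex function. Thus Theorem \ref{crit} answers the question of Mendel and Naor in the negative. In fact their logarithm is optimal, and the obstruction applies to maps which are far from bi-Lipschitz.

\begin{cor}\label{cor}
Let $1<p<2$.
\begin{enumerate}
\item[(A)] If $F(s)/s\to0$ as $s\to\infty$ and $F(\ell_p)$ embeds into $L_p$, then there is $c>0$ such that $F(s)\ge cs(\log(1/s))^{1/p}$ for all small $s$.
\item[(B)] If $f\colon\ell_p\to L_p$ is bounded and Lipschitz, then for every $s>0$,
\[
\inf\{\|f(x)-f(y)\|_p \mid \|x-y\|_p\ge s\}=0.
\]
\end{enumerate}
\end{cor}

The remaining exponents are handled by known methods. We include them to complete the classification.

\begin{prop}\label{rest}
Let $1\le q\le2$ and $1\le p<\infty$.
\begin{enumerate}
\item[(A)] If $p<q$, or $q=2$, or $p=q=1$, then $F(L_q)$ embeds into $L_p$.
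\item[(B)] Let $q<2$ and $q<p$, and put $\bar p:=\min\{p,2\}$. Then $F(L_q)$ embeds into $L_p$ if and only if there is $C$ such that
\begin{equation}\label{decr}
F(t)^{\bar p}/t^q\le C\,F(s)^{\bar p}/s^q,\qquad 0<s\le t.
\end{equation}
\end{enumerate}
\end{prop}

\begin{rem}
{\sc Table} 1 lists all the cases.

\begin{table}[h]
\renewcommand{\arraystretch}{1.2}
\caption{When $F(L_q)$ embeds into $L_p$.}
\begin{tabular}{|c|c|c|c|}
\hline
 & $p<q$ & $p=q$ & $p>q$\\ \hline
$q=1$ & -- & always & iff \eqref{decr} holds\\ \hline
$1<q<2$ & always & iff $g_F\asymp$ convex & iff \eqref{decr} holds\\ \hline
$q=2$ & always & always & always\\ \hline
$q>2$ & never & iff $F(s)\asymp s$ & iff $F(s)\asymp s^{q/p}$\\ \hline
\end{tabular}
\end{table}

Parts of the last row have earlier sources. The entry ``never'' follows from the theory of metric cotype \cite{MN08}. The embedding for $F(s)=s^{q/p}$ is in \cite[Remark 5.10]{MN04}. For $2<q<p$, Naor \cite{N} proved that $F(s)=s^\theta$ requires $\theta\le q/p$, improving a bound of Naor and Schechtman \cite{NS16}. We also recall an announcement by Eskenazis and Naor concerning powers in the range $q>2$. We have not seen that manuscript, and we claim no priority for Theorem \ref{large} when $F$ is a power. See \cite{AB,BL} for more on powers of the Lebesgue distances.
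\end{rem}

The main tool is Proposition \ref{key}. It bounds the defect in Enflo's roundness inequality \cite{E} by the derivative of the map, truncated at the size of an independent increment. Smoothing on tori is familiar from \cite{MN08,NS16}. The splitting of a gradient into small and large entries follows the idea of Rosenthal's inequality \cite{R}. The summation over scales in Section \ref{sec:crit} is a Hardy-type argument, suggested to us by Mironescu's theorem on powers of Sobolev functions \cite{Mi}.

\subsection*{Application}
The proof of Theorem \ref{crit} is quantitative, and it gives the exact order of the distortion in finite dimensions.

\begin{thm}\label{fin}
Let $1<p<2$. There is $C_p$ such that for all $n\ge3$,
\[
\frac1{C_p}\Bigl(\frac{\log n}{\log\log n}\Bigr)^{1/p}\le c_p\bigl(T(\ell_p^n)\bigr)\le C_p\Bigl(\frac{\log n}{\log\log n}\Bigr)^{1/p}.
\]
\end{thm}

We also deduce that the Euclidean cone over $L_p$ does not embed into $L_p$ unless $p\in\{1,2\}$ (Corollary \ref{cone}).

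\section{Preliminaries}

This section fixes the notation and describes the elementary embeddings and the test spaces.

\subsection{Conventions}
We write $A\lesssim B$ if $A\le CB$ with $C$ depending only on $p$ and $q$, and $A\asymp B$ if $A\lesssim B\lesssim A$. A separable subspace of any $L_p(\mu)$ is isometric to a subspace of $L_p$. Hence any $L_p(\mu)$ may serve as the target for a separable space. Complex scalars are allowed at the cost of a factor $\sqrt2$.

\begin{dfn}[Regular function]
A continuous nondecreasing function $F\colon[0,\infty)\to[0,\infty)$ is \emph{regular} if $F^{-1}(0)=\{0\}$ and $F(s)/s$ is nonincreasing.
\end{dfn}

A regular function is subadditive, hence metric preserving, and satisfies
\begin{equation}\label{reg}
F(t)\le\max\{1,t/s\}F(s),\qquad s,t>0.
\end{equation}

If $\zeta_j$ are independent symmetric real random variables and $1\le p\le2$, then
\begin{equation}\label{type}
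\E\Bigl|\sum_j\zeta_j\Bigr|^p\le\E\Bigl(\sum_j\zeta_j^2\Bigr)^{p/2}\le\sum_j\E|\zeta_j|^p,
\end{equation}
as one sees by conditioning on the absolute values.

\subsection{Elementary embeddings}
Let $1\le q\le2$. There is a linear map $x\mapsto\xi(x)$ from $L_q$ to a space of random variables such that $\xi(x)$ has the law of $\|x\|_q\xi$, where $\E e^{it\xi}=e^{-|t|^q}$. If $q<2$, then $y^q\,\Prob(|\xi|>y)$ has a positive finite limit as $y\to\infty$ (see \cite{BDK,ST}). Define the regular function
\[
\Lambda(s):=\begin{cases}s\,(1+\log(1/s))^{1/p}&\text{if }0<s\le1,\\ 1&\text{if }s>1,\end{cases}\qquad\Lambda(0):=0,
\]
and put
\[
F_0:=\begin{cases}T&\text{if $p<q$, or $q=2$, or $p=q=1$,}\\ T^{q/p}&\text{if $q<2$ and $q<p$,}\\ \Lambda&\text{if }1<p=q<2.\end{cases}
\]

\begin{lem}[cf.~\cite{MN04,MN15}]\label{elem}
We have $c_p(F_0(L_q))\lesssim1$. Except when $p=q=1$, we also have
\begin{equation}\label{stable}
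\E|e^{is\xi}-1|^p\asymp F_0(s)^p,\qquad s>0.
\end{equation}
\end{lem}

\begin{proof}
Suppose that $(p,q)\ne(1,1)$. For large $y$, the quantity $\E|\xi|^p\one_{\{|\xi|\le y\}}$ has the order $1$, $y^{p-q}$ or $\log y$ in the three cases defining $F_0$. We have $|e^{it}-1|\le\min\{|t|,2\}$, and $|e^{it}-1|\ge|t|/2$ for $|t|\le1$. Together with the tail estimate, this gives \eqref{stable} for small $s$. For the other $s$ it follows from
\[
2^p\ge\E|e^{is\xi}-1|^p\ge(1-e^{-s^q})^p.
\]
The map $x\mapsto e^{i\xi(x)}$ is the required embedding.

Let $p=q=1$. Let $A_x\subset[0,1]\times\R$ be the region between the graph of $x$ and the axis, and let $\Pi$ be a Poisson process of unit intensity on $[0,1]\times\R$. The symmetric difference of $A_x$ and $A_y$ has area $\|x-y\|_1$. Hence the images of $x$ and $y$ under $x\mapsto(-1)^{\#(\Pi\cap A_x)}$ are at $L_1$-distance $1-e^{-2\|x-y\|_1}$.
\end{proof}

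By dilation, the same distortion bound holds for $s\mapsto aF_0(s/\tau)$ with any $a,\tau>0$.

\subsection{Products of circles}
For $r>0$ and $n\in\N$, let $X_r^n:=(\R/2\pi r\Z)^n$ with its Haar probability measure. For a map $\varphi$ on $X_r^n$ and $z\in\R^n$, we write
\[
\Delta_z\varphi(x):=\varphi(x+z)-\varphi(x).
\]
Define $\iota\colon X_r^n\to\ell_q^{2n}$ by
\[
\iota(x):=\bigl(r\cos(x_j/r),\,r\sin(x_j/r)\bigr)_{j=1}^n.
\]
Translation by $z$ moves the $j$-th pair of coordinates by the chordal distance $2r|\sin(z_j/2r)|$. This is the transform of the geodesic distance used in \cite[Section 6]{K}. Since the $\ell_q$ and Euclidean norms of the plane differ by a factor at most $\sqrt2$, we obtain
\begin{equation}\label{chord}
\|\Delta_z\iota(x)\|_q\le2\|z\|_q,\qquad \|\Delta_z\iota(x)\|_q\ge\tfrac13\|z\|_q\ \text{ if }\|z\|_\infty\le\pi r.
\end{equation}

\begin{lem}\label{approx}
Let $\omega$ be regular and let $f\colon\ell_q^{2n}\to L_p$ satisfy $\|f(x)-f(y)\|_p\le\omega(\|x-y\|_q)$. For every $\eta>0$ there is a map $h$ from $X_r^n$ to a subspace of $L_p$ isometric to some $\ell_p^m$ such that
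\[
\|h(x)-f(\iota(x))\|_p\le\eta,\qquad\|\Delta_zh(x)\|_p\le2\omega(\|z\|_q)
\]
for all $x$ and $z$.
\end{lem}

\begin{proof}
The conditional expectations with respect to the dyadic partitions of $[0,1]$ are contractions of $L_p$. They converge to the identity uniformly on the compact set $f(\iota(X_r^n))$. Compose $f\circ\iota$ with one of them, and use \eqref{chord} and \eqref{reg}.
\end{proof}

\section{Metric preserving functions}

In this section we reduce the problem to regular functions, pass to limits of transforms, and analyze the convexity condition of Theorem \ref{crit}.

\subsection{Regularization and convergence}

\begin{lem}\label{conc}
Let $\phi\colon[0,\infty)\to[0,\infty)$ be continuous with $\phi^{-1}(0)=\{0\}$. Suppose that $\phi(s)\le C(1+s/t)\phi(t)$ for all $s,t>0$. Then $\phi$ is comparable to a concave regular function. This applies to every continuous metric preserving function.
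\end{lem}

\begin{proof}
The function $\hat\phi(s):=\inf_{t>0}C(1+s/t)\phi(t)$ is concave and nondecreasing, and $\phi\le\hat\phi\le2C\phi$.

Let $F$ be metric preserving. Considering three-point spaces shows that $F$ is subadditive, that $F^{-1}(0)=\{0\}$, and that $F(s)\le2F(t)$ for $s\le2t$ (see \cite{C}). With $k:=\lceil s/t\rceil$ we get $F(s)\le kF(s/k)\le2(1+s/t)F(t)$.
\end{proof}

Our statements about a general $F$ do not change if $F$ is replaced by a comparable function. From now on we therefore assume that $F$ is regular.

\begin{lem}\label{limit}
Let $X$ be a separable metric space and let $F_1,F_2,\dots$ be regular functions with $c_p(F_k(X))\le D$ for all $k$.
\begin{enumerate}
\item If $F=(\sum_{k\le m}a_kF_k^p)^{1/p}$ with $a_k>0$, then $c_p(F(X))\le D$.
\item If $F_k$ converges pointwise to a regular function $F$, then $c_p(F(X))\le D$.
\end{enumerate}
\end{lem}

\begin{proof}
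For (1), take the $\ell_p$-sum of suitable multiples of the embeddings. For (2), choose embeddings $f_k$ of $F_k(X)$ with distortion at most $D+1/k$ which vanish at a fixed point of $X$. Then $(f_k(x))_k$ is bounded for each $x$. These sequences define an embedding of $F(X)$, with distortion at most $D$, into an ultrapower of $L_p$. Such an ultrapower is an $L_p(\mu)$ space \cite{H}.
\end{proof}

\subsection{The convexity condition}
In this subsection $1<p<2$ and $g:=g_F$. Since $F$ is regular, $g$ is nonincreasing and $2^{pu}g(u)$ is nondecreasing.

\begin{lem}\label{three}
Suppose that there is $C$ such that
\begin{equation}\label{three:eq}
g(u)\le C\Bigl(g(u+L)+\frac LN\,g(u-2N)\Bigr),\qquad u\in\R,\ L,N\in\N.
\end{equation}
Then $g$ is comparable to a convex function.
\end{lem}

\begin{proof}
Let $x,y>0$ and $\lambda:=y/(x+y)$. We claim that
\begin{equation}\label{almost}
g(u)\le C'\bigl(\lambda g(u-x)+(1-\lambda)g(u+y)\bigr)
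\end{equation}
with $C'$ independent of $u,x,y$. If $y\ge x$, then $g(u)\le2\lambda g(u-x)$. Let $y<x$, so that $1-\lambda\ge1/2$. If $y\le2$, then $g(u)\le4^pg(u+y)$. If $y>2$, apply \eqref{three:eq} with $L=\lceil y\rceil$ and $N=\lfloor x/2\rfloor$, for which $L/N\le8y/x\le16\lambda$. This proves \eqref{almost}.

In one variable, the convex envelope of $g$ at $u$ is the infimum of the convex combinations of two values of $g$ with barycenter $u$. By \eqref{almost}, this envelope is comparable to $g$.
\end{proof}

\begin{lem}\label{rep}
If $g$ is comparable to a convex function, then there are numbers $a\ge0$ and $b_k\ge0$, $k\in\Z$, such that $F(s)^p$ is comparable to
\[
as^p+\sum_{k\in\Z}b_k\bigl(2^k\Lambda(2^{-k}s)\bigr)^p.
\]
\end{lem}

\begin{proof}
Put $\psi(j):=j+1$ for $j\ge0$ and $\psi(j):=2^{pj}$ for $j<0$. By \eqref{reg} it suffices to consider $s=2^u$ with $u\in\Z$. We therefore need $g(u)$ to be comparable to $a+\sum_kb_k\psi(k-u)$ on $\Z$.

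Let $G$ be convex with $G\le g\le C_0G$. Being bounded on $[0,\infty)$, $G$ is nonincreasing. With $a:=\lim_{u\to\infty}G(u)$ and $d_k:=G(k)-2G(k+1)+G(k+2)\ge0$, we have
\begin{equation}\label{second}
G(u)=a+\sum_{k\ge u}(k-u+1)d_k,\qquad u\in\Z.
\end{equation}
The choice $b_k=d_k$ may be too large where $F$ is almost constant, so we group the indices according to the size of $F$. Let $H(k):=F(2^k)^p=2^{pk}g(k)$ and
\[
B_m:=\{k\in\Z\mid2^m\le H(k)<2^{m+1}\}.
\]
We consider only those $m\in\Z$ with $B_m\neq\emptyset$. Each $B_m$ is an interval, and it has a least element $k_m$ because $F$ is continuous at $0$. Note that
\begin{equation}\label{block}
g(k)\le2\cdot2^{p(k_m-k)}g(k_m),\qquad k\in B_m.
\end{equation}
Fix $l\in\N$ with $4C_0(l+1)2^{-pl}\le1$, and put
\[
a_m:=\sum_{k=k_m}^{k_m+l-1}d_k,\qquad W(u):=a+\sum_ma_m\psi(k_m-u).
\]
We show that $W$ is comparable to $g$ on $\Z$.

We begin with the upper bound. By \eqref{second}, $a$ and the terms with $k_m\ge u$ contribute at most $lG(u)$. If $k_m<u$, then $a_m\le g(k_m)$ gives $a_m\psi(k_m-u)\le2^{m+1-pu}$, and we have $2^m\le H(u)$. These terms contribute at most $4g(u)$.

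For the lower bound, call $B_m$ \emph{long} if $k_m+l\in B_m$, and \emph{short} otherwise. If $B_m$ is long, then \eqref{second} and \eqref{block} give
\[
G(k_m)\le la_m+(l+1)G(k_m+l)\le la_m+\tfrac12G(k_m),
\]
so that $G(k_m)\le2la_m$. Thus in both cases
\begin{equation}\label{mass}
\sum_{k\in B_m}(k-k_m+1)d_k\le2la_m.
\end{equation}
Let $S_m$ be the part of the sum in \eqref{second} with $k\in B_m$. We bound it by a constant multiple of $a_m\psi(k_m-u)$.
\begin{itemize}
\item If $k_m\ge u$, then $k-u+1\le(k-k_m+1)(k_m-u+1)$ for $k\in B_m$. By \eqref{mass}, $S_m\le2la_m\psi(k_m-u)$.
\item If $k_m<u$ and $u\notin B_m$, then $S_m=0$.
\item If $k_m<u\in B_m$ and $B_m$ is short, then $S_m\le2la_m\le2l\,2^{pl}a_m\psi(k_m-u)$.
\item If $k_m<u\in B_m$ and $B_m$ is long, then $S_m\le g(u)\le4C_0la_m\psi(k_m-u)$ by \eqref{block}.
\end{itemize}
Summing over $m$, we see that $G$ is at most a constant multiple of $W$.
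\end{proof}

\section{The defect of additivity}

In this section we prove the inequality on which both main theorems rest. Let $1<p<\infty$. For real numbers $a,b,a',b'$, put
\begin{align*}
Q&:=|a-b|^p+|a'-b'|^p+|a-a'|^p+|b-b'|^p-|a-b'|^p-|a'-b|^p,\\
A&:=\max\{|a-b|,|a'-b'|\},\qquad B:=\max\{|a-a'|,|b-b'|\},
\end{align*}
and let $\mu:=\min\{A,B\}$ and $\nu:=\max\{A,B\}$.

\begin{lem}\label{four}
If $p\le2$, then $|Q|\lesssim\mu^p$. If $p\ge2$, then $|Q|\lesssim\mu\nu^{p-1}$.
\end{lem}

\begin{proof}
Exchanging $b$ and $a'$ preserves $Q$ and exchanges $A$ and $B$, so we may assume that $\mu=A$. Put $w:=a'-a$, $\alpha:=b-a$, $\beta:=b'-a'$ and $\chi(t):=|t|^p$. Then $|\alpha|,|\beta|\le\mu$, $|w|\le\nu$, and
\[
Q=|\alpha|^p+|\beta|^p+\int_0^\beta\bigl(\chi'(w+t-\alpha)-\chi'(w+t)\bigr)\,dt.
\]
If $p\le2$, the integrand is at most $2p|\alpha|^{p-1}$ in absolute value. If $p\ge2$, it is at most $2p(3\nu)^{p-1}$.
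\end{proof}

Define
\[
K(w,z):=|z|\min\{|z|,|w|\}^{p-1},\qquad w,z\in\R.
\]

\begin{lem}\label{path}
Let $h_0,h_1\in C^1([0,1])$ and $w:=h_1-h_0$. For
\[
(a,b,a',b')=(h_0(0),h_0(1),h_1(0),h_1(1)),
\]
we have
\[
\mu^p\le8^p\int_0^1\bigl(K(w,h_0')+K(w,h_1')\bigr)\,dt.
\]
\end{lem}

\begin{proof}
Assume that $\mu>0$, and let $I:=\{t\in[0,1]\mid|w(t)|\ge\mu/2\}$. We claim that
\[
\int_I(|h_0'|+|h_1'|)\,dt\ge\mu/2.
\]
If $I=[0,1]$, the integral is at least $A\ge\mu$. Otherwise we start from an endpoint at which $|w|=B\ge\mu$ and move until $|w|$ first equals $\mu/2$. The interval covered lies in $I$, and $w$ varies on it by at least $\mu/2$. This proves the claim.

Hence $\int_I|h_k'|\ge\mu/4$ for $k=0$ or $k=1$. The integral of $|h_k'|$ over $I\cap\{|h_k'|>\mu/8\}$ is then at least $\mu/8$. On this set $K(w,h_k')\ge(\mu/8)^{p-1}|h_k'|$, and the lemma follows.
\end{proof}

Let $\varphi\colon X_r^n\to\ell_p^m$ be of class $C^1$. We regard it as a real function on $X_r^n\times\{1,\dots,m\}$, and $\int$ denotes integration with respect to the product of the Haar and counting measures. For independent random vectors $Z,v\in\R^n$ with finitely many values, put
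\[
\En(Z):=\E\int|\Delta_Z\varphi|^p,\qquad J(Z,v):=\E\int K(\Delta_Z\varphi,\partial_v\varphi),
\]
where $\partial_v\varphi:=\sum_jv_j\partial_j\varphi$.

\begin{prop}\label{key}
Suppose in addition that $Z$ and $v$ are symmetric, and let
\[
\delta:=\En(v)+\En(Z)-\En(Z+v).
\]
\begin{enumerate}
\item If $p\le2$, then $|\delta|\lesssim J(Z,v)$.
\item If $p\ge2$, then $|\delta|\lesssim J(Z,v)^{1/p}\bigl(\En(v)+\En(Z)\bigr)^{1-1/p}$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply the two lemmas, in each coordinate of $\varphi$, to
\[
h_0(t):=\varphi(x+tv),\qquad h_1(t):=\varphi(x+Z+tv).
\]
The Haar measure is translation invariant, and $Z-v$ has the law of $Z+v$. Hence $\E\int Q=2\delta$ and $\E\int\nu^p\le2(\En(v)+\En(Z))$.

Fix $t$, $v$ and $Z$. The substitution $y=x+tv$ turns $K(w,h_0')$ into $K(\Delta_Z\varphi(y),\partial_v\varphi(y))$. The substitution $y=x+Z+tv$ turns $K(w,h_1')$ into $K(\Delta_{-Z}\varphi(y),\partial_v\varphi(y))$. Since $(-Z,v)$ has the law of $(Z,v)$, Lemma \ref{path} gives
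\[
\E\int\mu^p\le2\cdot8^pJ(Z,v).
\]
Now (1) follows from Lemma \ref{four}, and (2) follows from Lemma \ref{four} and H\"older's inequality.
\end{proof}

\section{Transforms of $L_p$ for $1<p<2$}\label{sec:crit}

In this section we prove Theorem \ref{crit} and Corollary \ref{cor}. Throughout, $1<p=q<2$. For a map $f$ between normed spaces, put
\[
\alpha_f(s):=\inf\{\|f(x)-f(y)\|\mid\|x-y\|\ge s\}.
\]

\subsection{An inequality between three scales}

\begin{prop}\label{scales}
Let $L,N\in\N$, $s>0$ and $n:=\lceil2^{pN}\rceil$. Let $\omega$ be regular, and let $f\colon\ell_p^{2n}\to L_p$ satisfy $\|f(x)-f(y)\|_p\le\omega(\|x-y\|_p)$. Then
\[
\Bigl(\frac{\alpha_f(s/6)}s\Bigr)^p\lesssim\Bigl(\frac{\omega(2^Ls)}{2^Ls}\Bigr)^p+\frac LN\Bigl(\frac{\omega(4^{-N}s)}{4^{-N}s}\Bigr)^p.
\]
\end{prop}

We test $f$ on $N$ random vectors. All of them have norm about $s$, but they are spread over very different numbers of coordinates. The point is that a given partial derivative can contribute substantially to only about $L$ of these tests.

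\begin{proof}
Put $S:=2^Ls$, $t:=4^{-N}s$, $\eta:=\omega(2^{-N}s)$ and
\[
W:=(\omega(S)/S)^p,\qquad M:=(\omega(t)/t)^p.
\]
Since $\omega$ is regular,
\begin{equation}\label{eta}
\eta^p\le2^{-pN}s^pM\le s^pM/N.
\end{equation}
Take $r:=s$ and let $h$ be given by Lemma \ref{approx} for this $\eta$. Define
\[
\varphi(x):=\int_{[0,1]^n}h(x+ty)\,dy.
\]
The derivative $\partial_j\varphi(x)$ is an average of values of $t^{-1}\Delta_{te_j}h$, and it is continuous in $x$. Using also $tn^{1/p}\le2^{1-N}s$, we get
\begin{equation}\label{smooth}
\begin{gathered}
\|\varphi(x)-f(\iota(x))\|_p\le5\eta,\qquad\|\Delta_z\varphi(x)\|_p\le2\omega(\|z\|_p),\\
\|\partial_j\varphi(x)\|_p^p\le2^pM.
\end{gathered}
\end{equation}

For $i=1,\dots,N$, let $\varepsilon_i:=2^{-i}s$ and $\pi_i:=2^{pi}/n\le1$, so that
\begin{equation}\label{norm}
\varepsilon_i^p\pi_i=s^p/n.
\end{equation}
Let $v_i\in\R^n$ have independent coordinates, each equal to $\varepsilon_i$ or $-\varepsilon_i$ with probability $\pi_i/2$ each, and to $0$ otherwise. The number of nonzero coordinates is binomial with mean $2^{pi}\ge1$. By the Paley--Zygmund inequality, $\|v_i\|_p\ge s/2$ with probability at least $1/8$. Thus \eqref{chord} and \eqref{smooth} give
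\begin{equation}\label{low}
\alpha_f(s/6)^p\lesssim\En(v_i)+\eta^p.
\end{equation}

Let $R:=\lceil2^{pL}\rceil$. For $0\le k\le R$, let $Z_{i,k}$ be a sum of $k$ independent copies of $v_i$. By \eqref{type}, $\E\|Z_{i,k}\|_p^p\le Rs^p\le2S^p$. Hence \eqref{reg} and \eqref{smooth} give
\begin{equation}\label{up}
\En(Z_{i,k})\lesssim\omega(S)^p=S^pW.
\end{equation}
Let $Z_i$ be $Z_{i,k}$ with $k$ chosen independently and uniformly from $\{0,\dots,R-1\}$. We take $v_1,\dots,v_N,Z_1,\dots,Z_N$ to be independent. By Proposition \ref{key} (1),
\[
\En(v_i)-\frac{\En(Z_{i,R})}R=\frac1R\sum_{k=0}^{R-1}\bigl(\En(v_i)+\En(Z_{i,k})-\En(Z_{i,k+1})\bigr)\lesssim J(Z_i,v_i).
\]
Together with \eqref{eta}, \eqref{low} and \eqref{up}, this yields
\begin{equation}\label{each}
\alpha_f(s/6)^p\lesssim s^pW+s^pM/N+J(Z_i,v_i),\qquad i=1,\dots,N.
\end{equation}
Averaging \eqref{each} over $i$, we see that the proposition follows from the next claim.

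\begin{claim}\label{sum}
We have $\sum_{i=1}^NJ(Z_i,v_i)\lesssim Ns^pW+Ls^pM$.
\end{claim}

\begin{proof}[Proof of Claim \ref{sum}]
Define thresholds by
\[
\theta_i:=\sum_{k=1}^i2^{(i-k)/2}\,\frac{|\Delta_{Z_k}\varphi|}{\varepsilon_k}\quad(1\le i\le N),\qquad\theta_i:=0\quad(i\le0).
\]
They are functions of the point of $X_r^n\times\{1,\dots,m\}$ and of $Z_1,\dots,Z_N$. They do not depend on $v_1,\dots,v_N$. We have, pointwise,
\begin{equation}\label{grow}
\theta_i\ge\sqrt2\,\theta_{i-1},\qquad|\Delta_{Z_i}\varphi|\le\varepsilon_i\theta_i.
\end{equation}
By \eqref{up} and Minkowski's inequality,
\[
\Bigl(\E\int\theta_i^p\Bigr)^{1/p}\lesssim\sum_{k=1}^i2^{(i-k)/2}\,2^{k+L}W^{1/p}\lesssim2^{i+L}W^{1/p}.
\]
Consequently
\begin{equation}\label{theta}
\varepsilon_i^p\,\E\int\theta_{i-L}^p\lesssim s^pW,\qquad i=1,\dots,N.
\end{equation}

Fix the point and the vectors $Z_1,\dots,Z_N$, and let $\E'$ denote expectation over $v_i$. Put $\lambda_j:=|\partial_j\varphi|$ and $w:=\Delta_{Z_i}\varphi$. We divide the indices $j$ with $\lambda_j>0$ into
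\[
I_1:=\{\lambda_j\le\theta_{i-L}\},\quad I_2:=\{\theta_{i-L}<\lambda_j\le\theta_i\},\quad I_3:=\{\lambda_j>\theta_i\},
\]
and write $\partial_{v_i}\varphi=z_1+z_2+z_3$ accordingly. The function $K(w,z)$ is nondecreasing in $|z|$, and $K(w,3z)\le3^pK(w,z)$. Hence
\[
K(w,\partial_{v_i}\varphi)\lesssim|z_1|^p+|z_2|^p+|w|^{p-1}|z_3|.
\]
For $y\ge0$ and $\theta>0$ we have $y^{p/2}\le\theta^p+\theta^{p-2}y$. Therefore
\[
\E'|z_1|^p\le\Bigl(\varepsilon_i^2\pi_i\sum_{j\in I_1}\lambda_j^2\Bigr)^{p/2}\le\varepsilon_i^p\theta_{i-L}^p+\varepsilon_i^p\pi_i\sum_{j\in I_1}\theta_{i-L}^{p-2}\lambda_j^2,
\]
where $I_1$ is empty if $\theta_{i-L}=0$. By \eqref{type} and \eqref{grow},
\[
\E'|z_2|^p\le\varepsilon_i^p\pi_i\sum_{j\in I_2}\lambda_j^p,\qquad|w|^{p-1}\E'|z_3|\le\varepsilon_i^p\pi_i\sum_{j\in I_3}\theta_i^{p-1}\lambda_j.
\]
In view of \eqref{norm}, we have proved that
\begin{equation}\label{point}
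\E'K(w,\partial_{v_i}\varphi)\lesssim\varepsilon_i^p\theta_{i-L}^p+\frac{s^p}n\sum_{j:\,\lambda_j>0}\lambda_j^p\,\kappa_i(\lambda_j),
\end{equation}
where
\[
\kappa_i(\lambda):=\begin{cases}(\lambda/\theta_{i-L})^{2-p}&\text{if }\lambda\le\theta_{i-L},\\ 1&\text{if }\theta_{i-L}<\lambda\le\theta_i,\\ (\theta_i/\lambda)^{p-1}&\text{if }\lambda>\theta_i.\end{cases}
\]

Fix $\lambda>0$. As $\theta_i$ is nondecreasing in $i$, the middle case occurs for at most $L$ values of $i$. By \eqref{grow}, the terms in the first and third cases are dominated by geometric series with first term $1$ and ratios $2^{-(2-p)/2}$ and $2^{-(p-1)/2}$. Both ratios are less than $1$, since $1<p<2$. Thus
\[
\sum_{i=1}^N\kappa_i(\lambda)\lesssim L.
\]
We now sum \eqref{point} over $i$, integrate, and take the expectation over $Z_1,\dots,Z_N$. By \eqref{theta} and \eqref{smooth},
\[
\sum_{i=1}^NJ(Z_i,v_i)\lesssim Ns^pW+\frac{Ls^p}n\sum_{j=1}^n\int|\partial_j\varphi|^p\lesssim Ns^pW+Ls^pM.\qedhere
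\]
\end{proof}

This finishes the proof of Proposition \ref{scales}.
\end{proof}

\subsection{Proof of Theorem \ref{crit}}

\begin{proof}[Proof of Theorem \ref{crit}]
The implication (1) $\Rightarrow$ (2) holds because $L_p$ contains $\ell_p$ isometrically.

Assume (2), and let $f$ be an embedding of $F(\ell_p)$ with distortion $D$. Then $\alpha_f(s/6)\ge F(s)/6$. We apply Proposition \ref{scales} to the restriction of $f$ to $\ell_p^{2n}$, with $\omega=DF$ and $s=2^u$. This gives \eqref{three:eq}, and (3) follows from Lemma \ref{three}.

Assume (3). By Lemma \ref{elem}, the transforms of $L_p$ by the functions $2^k\Lambda(2^{-k}s)$ embed into $L_p$ with uniformly bounded distortion. So does $L_p$ itself. We apply Lemma \ref{limit} (1) to the partial sums of the series in Lemma \ref{rep}, and then Lemma \ref{limit} (2) to their limit. This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
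In (A), $g_F$ is comparable to a positive convex function which tends to $0$ at $+\infty$. Such a function has negative slope somewhere. It is therefore at least $c|u|$ near $-\infty$ for some $c>0$, which is the assertion.

In (B), Proposition \ref{scales} applies with $\omega=CT$ for some $C$. Hence, for all $L,N\in\N$ and $s>0$,
\[
\alpha_f(s/6)^p\lesssim C^p\bigl(2^{-pL}+s^pL/N\bigr).
\]
Let $N\to\infty$ and then $L\to\infty$.
\end{proof}

\section{The other exponents}

Here we prove Theorem \ref{large} and Proposition \ref{rest}.

\subsection{Proof of Theorem \ref{large}}
For $q>2$, the defect in Proposition \ref{key} disappears as the dimension tends to infinity.

\begin{prop}\label{add}
Let $q>2$ and $p\ge2$. If $F(\ell_q)$ embeds into $L_p$ with distortion $D$, then
\[
(6D)^{-p}\le\frac{F(R^{1/q}s)^p}{R\,F(s)^p}\le(6D)^p,\qquad s>0,\ R\in\N.
\]
\end{prop}

\begin{proof}
Let $f$ be the embedding. Fix $s$ and $R$, and put $r:=Rs$. For each $n$, let $h_n$ be the map on $X_r^n$ given by Lemma \ref{approx} with $\omega=DF$ and $\eta=1/n$. Let $\gamma$ be a standard Gaussian vector in $\R^n$, and put
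\[
\varphi_n(x):=\E\,h_n(x+n^{-1/2}\gamma),\qquad\eta_n:=\bigl(\E F(n^{-1/2}\|\gamma\|_q)^p\bigr)^{1/p}.
\]
We have $(\E\|\gamma\|_q^p)^{1/p}\lesssim n^{1/q}$ and $q>2$. Hence \eqref{reg} gives $\limsup_n\eta_n\le F(\varepsilon)$ for every $\varepsilon>0$, that is, $\eta_n\to0$. The map $\varphi_n$ is smooth and
\begin{equation}\label{close}
\|\varphi_n(x)-f(\iota(x))\|_p\le1/n+2D\eta_n.
\end{equation}
In each coordinate of the target,
\[
\nabla\varphi_n(x)=\sqrt n\,\E\bigl[\Delta_{n^{-1/2}\gamma}h_n(x)\,\gamma\bigr].
\]
By Bessel's inequality and $p\ge2$, the Euclidean norm of this gradient is at most $\sqrt n\,(\E|\Delta_{n^{-1/2}\gamma}h_n(x)|^p)^{1/p}$. Thus
\begin{equation}\label{grad}
\int\bigl(|\nabla\varphi_n|/\sqrt n\bigr)^p\le(2D\eta_n)^p.
\end{equation}

Let $v$ be uniform on $\{\pm se_1,\dots,\pm se_n\}$. For $0\le k\le R$, let $Z_k$ be a sum of $k$ independent copies of $v$, independent of $v$. We write $\En_n$ and $J_n$ for the quantities associated with $\varphi_n$. The numbers $\En_n(Z_k)$ are at most $(2DF(Rs))^p$. Passing to a subsequence, we may assume that they converge to limits $\En_\infty(k)$.

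The expectation of $|\partial_v\varphi_n|$ over $v$ is at most $s|\nabla\varphi_n|/\sqrt n$, and $K(w,z)\le|w|^{p-1}|z|$. By H\"older's inequality and \eqref{grad},
\[
J_n(Z_k,v)\le\En_n(Z_k)^{1-1/p}\cdot2Ds\eta_n\longrightarrow0.
\]
Proposition \ref{key} (2) now gives $\En_\infty(k+1)=\En_\infty(k)+\En_\infty(1)$ for $k<R$. Therefore
\[
\En_\infty(R)=R\,\En_\infty(1).
\]
On the other hand, with probability tending to $1$ the summands of $Z_k$ lie on distinct axes, and then $\|Z_k\|_q=k^{1/q}s$. By \eqref{chord} and \eqref{close},
\[
\bigl(F(k^{1/q}s)/3\bigr)^p\le\En_\infty(k)\le\bigl(2DF(k^{1/q}s)\bigr)^p.
\]
Taking $k=1$ and $k=R$ proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Clearly (1) implies (2). Assume (2), and first let $p\ge2$. For $0<s\le t$, put $R:=\lfloor(t/s)^q\rfloor$, so that $R^{1/q}s\le t\le2R^{1/q}s$. By Proposition \ref{add} and \eqref{reg}, the ratio of $F(t)^p/t^q$ to $F(s)^p/s^q$ lies between two positive constants independent of $s$ and $t$. Thus $F(s)$ is comparable to $s^{q/p}$. Since $F(s)/s$ is nonincreasing, this forces $q\le p$.

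If $p<2$, then $L_p$ with the distance $\|x-y\|_p^{p/2}$ embeds isometrically into $L_2$ \cite{S}. Hence $F^{p/2}(\ell_q)$ embeds into $L_2$, which we have just excluded. So (2) implies (3).

The implication (3) $\Rightarrow$ (1) is trivial for $p=q$. For $p>q$ it is \cite[Remark 5.10]{MN04}. Explicitly, with $\beta:=(q-1)/p$, send $x\in L_q$ to the function
\[
(t,y)\mapsto|y-x(t)|^\beta-|y|^\beta\quad\text{on }[0,1]\times\R.
\]
A change of variables shows that the $L_p$-distance between the images of $x$ and $x'$ is a fixed positive multiple of $\|x-x'\|_q^{q/p}$.
\end{proof}

\subsection{Proof of Proposition \ref{rest}}

\begin{proof}
We first construct the embeddings. In (B) we may assume that $p\le2$, because $L_2$ embeds isometrically into $L_p$. Put $\sigma:=p$ in (A) and $\sigma:=q$ in (B), so that $F_0=T^{\sigma/p}$. The function $\phi(t):=F(t^{1/\sigma})^p$ satisfies the hypothesis of Lemma \ref{conc}, by regularity in (A) and by \eqref{decr} in (B). It is thus comparable to a concave regular function. The latter is a pointwise limit of finite sums $\sum_ka_k\min\{t,\tau_k\}$ with $a_k,\tau_k>0$. Each function $s\mapsto\min\{s^\sigma,\tau\}^{1/p}$ is a dilate of $F_0$. By Lemmas \ref{elem} and \ref{limit}, $F(L_q)$ embeds into $L_p$.

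For the necessity in (B), we use that $L_p$ has Enflo type $\bar p$ \cite{E,NS02}. That is, for any map from a discrete $n$-cube to $L_p$, the mean $\bar p$-th power of the diagonals is at most $C_pn$ times the mean $\bar p$-th power of the edges. Applied to the image of $\{0,s\}^n\subset\ell_q$ under an embedding of distortion $D$, this gives
\[
F(n^{1/q}s)^{\bar p}\lesssim D^{\bar p}\,nF(s)^{\bar p}.
\]
Taking $n=\lceil(t/s)^q\rceil$ yields \eqref{decr}.
\end{proof}

\section{Application: truncations and cones}

\subsection{Truncation in finite dimensions}

\begin{proof}[Proof of Theorem \ref{fin}]
Since $c_p(T(\ell_p^n))$ is at least $1$ and is nondecreasing in $n$, we may assume that $n$ is large.

For the lower bound, let $N$ be the largest integer with $2\lceil2^{pN}\rceil\le n$, so that $N\asymp\log n$. Suppose that $T(\ell_p^n)$ embeds into $L_p$ with distortion $D$. Proposition \ref{scales} with $\omega=DT$, $s=1$ and $L=\lceil\log_2N\rceil$ gives
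\[
1\lesssim D^p\bigl(2^{-pL}+L/N\bigr)\lesssim D^p\,\frac{\log N}N.
\]

For the upper bound, put
\[
N:=\log n,\qquad\tau:=N^{1/p},\qquad D:=(N/\log N)^{1/p}.
\]
Let $\xi_1,\dots,\xi_n$ be independent copies of the $p$-stable variable $\xi$, and let $\xi(x):=\sum_jx_j\xi_j$. The event $\Omega_0:=\{\max_j|\xi_j|\le n^4\}$ has a complement of probability $\lesssim n^{-3}$. Define
\[
\Phi(x):=D\,e^{i\xi(x)/\tau}\,\one_{\Omega_0}.
\]
Let $x,y\in\ell_p^n$ and $t:=\|x-y\|_p$. Applying \eqref{type} to the truncated variables, we get
\[
\E|\xi(x-y)|^p\one_{\Omega_0}\le t^p\,\E|\xi|^p\one_{\{|\xi|\le n^4\}}\lesssim t^pN.
\]
As $|\Phi|\le D$, it follows that $\|\Phi(x)-\Phi(y)\|_p\lesssim D\,T(t)$. On the other hand, \eqref{stable} gives
\[
\|\Phi(x)-\Phi(y)\|_p^p\ge D^p\bigl(c\,\Lambda(t/\tau)^p-Cn^{-3}\bigr)
\]
with $c,C>0$ depending only on $p$. Moreover,
\[
\Lambda(t/\tau)^p\ge\Lambda(T(t)/\tau)^p\ge T(t)^p\,\frac{\log N}{pN}.
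\]
If $t\ge n^{-1/p}$, the last quantity is much larger than $n^{-3}$, and so $\|\Phi(x)-\Phi(y)\|_p\gtrsim T(t)$.

For smaller distances we use the map $\iota$ of Section 2 with $r:=n^{-1/p}$, viewed as a map on $\ell_p^n$. Its image has diameter $\lesssim rn^{1/p}=1$. By \eqref{chord}, $\|\iota(x)-\iota(y)\|_p\lesssim T(t)$ for all $t$, and $\|\iota(x)-\iota(y)\|_p\ge t/3$ for $t\le r$. Hence $\Phi\oplus\iota$ embeds $T(\ell_p^n)$ into $L_p$ with distortion $\lesssim D$.
\end{proof}

\subsection{Euclidean cones}
The \emph{Euclidean cone} over a metric space $(X,d)$ is the completion of $(0,\infty)\times X$ with respect to the distance
\[
\bigl(s^2+t^2-2st\cos\min\{d(x,y),\pi\}\bigr)^{1/2}
\]
between $(s,x)$ and $(t,y)$. Mendel and Naor \cite{MN15} proved that the cone over $L_1$ embeds into $L_1$.

\begin{cor}\label{cone}
If $1<p<\infty$ and $p\ne2$, then the Euclidean cone over $L_p$ does not embed into $L_p$.
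\end{cor}

\begin{proof}
The slice $\{1\}\times L_p$ of the cone is $F(L_p)$ with $F(s)=2\sin(\min\{s,\pi\}/2)$. This function is comparable to $T$. Apply Corollary \ref{cor} (A) if $p<2$, and Theorem \ref{large} if $p>2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AMM} I.~Aharoni, B.~Maurey, and B.~S.~Mityagin, \emph{Uniform embeddings of metric spaces and of Banach spaces into Hilbert spaces}, Israel J. Math. \textbf{52} (1985), 251--265.

\bibitem{AB} F.~Albiac and F.~Baudier, \emph{Embeddability of snowflaked metrics with applications to the nonlinear geometry of the spaces $L_p$ and $\ell_p$ for $0<p<\infty$}, J. Geom. Anal. \textbf{25} (2015), 1--24.

\bibitem{BL} F.~Baudier and G.~Lancien, \emph{Asymptotic and nonlinear geometries of Banach spaces and their interactions}, arXiv:2512.00817.

\bibitem{BDK} J.~Bretagnolle, D.~Dacunha-Castelle, and J.-L.~Krivine, \emph{Lois stables et espaces $L^p$}, Ann. Inst. H. Poincar\'e Sect. B \textbf{2} (1966), 231--259.

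\bibitem{C} P.~Corazza, \emph{Introduction to metric-preserving functions}, Amer. Math. Monthly \textbf{106} (1999), 309--323.

\bibitem{E} P.~Enflo, \emph{On the nonexistence of uniform homeomorphisms between $L_p$-spaces}, Ark. Mat. \textbf{8} (1969), 103--105.

\bibitem{H} S.~Heinrich, \emph{Ultraproducts in Banach space theory}, J. Reine Angew. Math. \textbf{313} (1980), 72--104.

\bibitem{K} D.~Kazukawa, \emph{Convergence of metric transformed spaces}, arXiv preprint (2020).

\bibitem{MN04} M.~Mendel and A.~Naor, \emph{Euclidean quotients of finite metric spaces}, Adv. Math. \textbf{189} (2004), 451--494.

\bibitem{MN08} M.~Mendel and A.~Naor, \emph{Metric cotype}, Ann. of Math. (2) \textbf{168} (2008), 247--298.

\bibitem{MN15} M.~Mendel and A.~Naor, \emph{Expanders with respect to Hadamard spaces and random graphs}, Duke Math. J. \textbf{164} (2015), 1471--1548.

\bibitem{Mi} P.~Mironescu, \emph{Superposition with subunitary powers in Sobolev spaces}, C. R. Math. Acad. Sci. Paris \textbf{353} (2015), 483--487.

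\bibitem{N} A.~Naor, \emph{Discrete Riesz transforms and sharp metric $X_p$ inequalities}, Ann. of Math. (2) \textbf{184} (2016), 991--1016.

\bibitem{NS02} A.~Naor and G.~Schechtman, \emph{Remarks on non linear type and Pisier's inequality}, J. Reine Angew. Math. \textbf{552} (2002), 213--236.

\bibitem{NS16} A.~Naor and G.~Schechtman, \emph{Metric $X_p$ inequalities}, Forum Math. Pi \textbf{4} (2016), e3.

\bibitem{R} H.~P.~Rosenthal, \emph{On the subspaces of $L^p$ $(p>2)$ spanned by sequences of independent random variables}, Israel J. Math. \textbf{8} (1970), 273--303.

\bibitem{ST} G.~Samorodnitsky and M.~S.~Taqqu, \emph{Stable non-Gaussian random processes}, Chapman \& Hall, New York, 1994.

\bibitem{S} I.~J.~Schoenberg, \emph{Metric spaces and positive definite functions}, Trans. Amer. Math. Soc. \textbf{44} (1938), 522--536.

\end{thebibliography}

\end{document}
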